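\documentclass[a4paper,11pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bo}{\mathfrak{b}}
\newcommand{\nil}{\mathfrak{n}}
\newcommand{\tor}{\mathfrak{t}}
\newcommand{\sli}{\mathfrak{s}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\N}{{\cal N}}
\newcommand{\LL}{{\cal L}}
\newcommand{\OO}{{\cal O}}
\newcommand{\KK}{{\cal K}}
\newcommand{\git}{/\!/}
\newcommand{\CH}{\mathrm{CH}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\def\qed{\hfill$\blacksquare$\medskip}

\title{Normality of the Nilpotent Variety in Bad Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
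\maketitle

\begin{abstract}
We prove that the nilpotent variety in the Lie algebra of a connected reductive group $G$ is normal and a
complete intersection, for every isogeny type and in every characteristic. This removes all restrictions from a
theorem of Kostant \cite{kostant} and answers a question left open by Cotner \cite{cotner}.
The same holds for the nilpotent variety in the dual of the Lie algebra, and all reduced fibres of the
adjoint and coadjoint quotient maps are normal local complete intersections.
At a torsion prime the ideal of the nilpotent variety need not be generated by invariants. We show that its
generators restrict on a Cartan subalgebra to the generalised invariants of the Weyl group, and that the
Springer map is purely inseparable of degree $\dim \CH^*(G)\otimes k$.
Finally, a transversal slice with a contracting $\Gm$-action shows that the adjoint quotient map has a section
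precisely when its null fibre is reduced. In odd characteristic this happens exactly for the non-torsion primes.
\end{abstract}

\section{Introduction}

This paper deals with the nilpotent variety $\N$ in the Lie algebra $\g$ of a connected reductive group $G$ over an
algebraically closed field $k$ of characteristic $p\geq 0$. For $p=0$ Kostant \cite{kostant} proved that $\N$ is a normal
complete intersection. His theorem was carried over to large $p$ by Veldkamp \cite{veldkamp}. Thanks to the work of Demazure
\cite{demazure} it is known under the so-called standard hypotheses, in particular in very good characteristic, see
\cite{jantzen}, Sections 7 and 8, and also \cite{bouthiercesnavicius} for the adjoint quotient away from the torsion primes.
For the nilpotent variety in $\g^*$ certain small characteristics were treated by Mathers \cite{mathers}.
Recently Cotner showed that the {\it unipotent} variety is a normal local complete intersection even if $p$ divides the order of
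the fundamental group. He left open whether $\N$ is always normal in bad characteristic, see \cite{cotner}, Section 1.1.
We prove that it is.

The classical proof describes $\N$ as the zero scheme of the basic invariants, checks that their differentials are
independent at a regular nilpotent element, and applies Serre's criterion. At a torsion prime this approach breaks down.
The invariants need not form a polynomial ring, and we shall see that their zero scheme is non-reduced
for every odd torsion prime. Nor can one use the Springer map $G\times^B\nil\to\N$ as a resolution, because it is no longer
birational.

Our main result (Theorem \ref{maintheorem}) holds for every $G$-module $V$ whose non-zero weights are roots and have
multiplicity one, so in particular for $\g$ and $\g^*$. It says that all fibres of the quotient map $V\to V\git G$, taken with their
reduced structure, are irreducible normal local complete intersections, and that the null cone is a global complete intersection.
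There is no hypothesis on $p$ or on the isogeny type, and the proof involves no case distinction.

We work with the algebra $M$ of functions on the Grothendieck-Springer space $G\times^B\bo$. It is a free
$k[\g]$-module, and it has a basis fixed by a maximal torus. The key step (Lemma \ref{constancy}) is that a
one-parameter subgroup of this torus contracts $\nil$, which forces the fibres of $M$ at all nilpotent elements to be isomorphic.
Hence the functions on $G\times^B\nil$ form a {\it flat} $k[\N]$-module, however inseparable the Springer map may be.
Normality then descends to $\N$, and the number of equations of $\N$ can be counted at a smooth point.

The same argument identifies the equations (Theorem \ref{equations} and Corollary \ref{adjointcase}). Their restrictions to a
Cartan subalgebra generate the kernel of the characteristic homomorphism into the Chow ring of $G/B$ with coefficients in $k$.
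This is the ideal of generalised invariants studied by Kac \cite{kac}. For $\mbox{E}_8$ in characteristic $2$, for instance,
$\N$ is cut out by forms of degrees $2,3,5,8,9,12,14,15$, and the Springer map has degree $128$.
As an application we give a criterion for the existence of a Kostant section (Theorem \ref{sections} and Corollary \ref{oddprimes}).

Several of our tools are well known. Koszul complexes for homogeneous subbundles go back to Kempf \cite{kempf:collapsing}.
In characteristic zero they were applied to the Springer resolution by Hesselink \cite{hesselink}, and the argument for
Proposition \ref{freeS} is the one used for differential operators in \cite{milicic}.
The relation between zero schemes of vector fields and cohomology rings is due to Carrell and Lieberman
\cite{carrelllieberman}, see \cite{hauselrychlewicz} for an equivariant version over the complex numbers.
Along the way we obtain $H^j(T^*(G/B),\OO)=0$ for $j>0$ and all $p$. For good $p$ this is contained in \cite{klt}.

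Section 2 introduces the notation and contains a vanishing result for certain bundles on the flag variety.
The algebra $M$ is studied in Section 3. In Section 4 we state and prove the main result, determine the equations
and construct the cross-section. The degrees of the equations for the exceptional groups are tabulated in the appendix.

\section{Bundles on the Flag Variety}

\subsection{Notation}

Let $G$ be a connected reductive group over $k$, with maximal torus $T$ and Borel subgroup $B\supset T$.
The Lie algebras of $G$, $B$, $T$ and of the unipotent radical of $B$ are $\g$, $\bo$, $\tor$ and $\nil$.
We write $\Delta$ for the root system, $\Delta^+$ for the roots of $B$, $W$ for the Weyl group, and
$\check{\nu}:\Gm\to T$ for the sum of the positive co-roots. Thus $\langle\alpha,\check{\nu}\rangle$ is twice the height of
$\alpha\in\Delta$.

The flag variety is $X:=G/B$. A $B$-module $E$ gives a vector bundle $G\times^BE$ on $X$ with sheaf of
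sections $\LL(E)$. The groups $H^j(X,\LL(E))$ are $G$-modules.
For a graded vector space $A$ we put $h_A(t):=\sum_i\dim A^i\,t^i$. Points of varieties are always closed points.

\subsection{Modules of Root Type}

\begin{definition}
A finite dimensional rational $G$-module $V$ is of root type if its weight space decomposition has the form
\begin{equation}
V=V_0\oplus\bigoplus_{\alpha\in\Psi}V_{\alpha},\qquad \Psi\subset\Delta,\quad \dim V_{\alpha}=1.
\end{equation}
We set $n:=\dim V$ and $r:=\dim V_0$.
\end{definition}

From now on $V$ is such a module. The set $\Psi$ is $W$-stable. Put $\Psi^+:=\Psi\cap\Delta^+$ and
\begin{equation}
V_+:=\bigoplus_{\alpha\in\Psi^+}V_{\alpha},\qquad V_{\geq}:=V_0\oplus V_+ .
\end{equation}
Both are $B$-submodules, and $B$ acts trivially on $V_{\geq}/V_+\cong V_0$. Hence the variety
$\widetilde{V}:=G\times^BV_{\geq}$ comes with two morphisms:
\begin{eqnarray}
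\pi:\widetilde{V}\to V,&& [g,v]\mapsto gv,\\
q:\widetilde{V}\to V_0,&& [g,v]\mapsto v \bmod V_+ .
\end{eqnarray}
The map $\pi$ is proper because $\widetilde{V}$ is closed in $X\times V$. The map $q$ is smooth and $G$-invariant.
For $x\in V_0$ we define
\begin{equation}
\widetilde{F}_x:=q^{-1}(x)=G\times^B(x+V_+),\qquad F_x:=\pi(\widetilde{F}_x)=G(x+V_+).
\end{equation}
The variety $\widetilde{F}_x$ is smooth and irreducible. So $F_x$ is an irreducible closed $G$-stable subset of $V$, and we
give it the reduced structure. We write $\N:=F_0$ and call the restriction $\mu:\widetilde{F}_0\to\N$ of $\pi$ the
{\it Springer map}.

\medskip
{\it Remark:} For $V=\g$ we have $V_+=\nil$, and $\N$ is the variety of nilpotent elements. For $V=\g^*$ the space $V_+$ is the
annihilator of $\bo$, so that $\N$ is the dual nilpotent variety and $\widetilde{F}_0=T^*X$. In both cases $\Psi=\Delta$.
The modules of dimension $26$ for $\mbox{F}_4$ and $7$ for $\mbox{G}_2$ are examples with $\Psi\neq\Delta$.

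\begin{lemma}
\label{elementary}
(i) A $T$-invariant polynomial on $V$ is constant on $x+V_+$ for each $x\in V_0$.\\
(ii) As a set, $\N\cap V_0=\{0\}$. In particular $\dim\N\leq n-r$.
\end{lemma}
{\it Proof:} For $v\in V_+$ we have $\lim_{t\to0}\check{\nu}(t)(x+v)=x$, which gives (i).
Let $x\in\N\cap V_0$. The set $\{gB\,|\,x\in gV_+\}$ is non-empty, closed and $T$-stable. By Borel's fixed point theorem it
contains a point $wB$ with $w\in W$. Hence $x\in wV_+\cap V_0=\{0\}$. The bound follows because every
component of $\N\cap V_0$ has dimension at least $\dim\N+r-n$. \qed

\subsection{A Vanishing Result}

Let $E:=(V/V_{\geq})^*$. This $B$-module has the weights $\Psi^+$, each with multiplicity one.
For $V=\g$ the sheaf $\LL(E)$ is $\Omega^1_X$ and the next statement is well known.
The proof below uses nothing but the weights of $E$. It rests on local cohomology along Schubert cells, as in \cite{kempf:cousin}.

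\begin{proposition}
\label{vanishing}
We have $H^j(X,\LL(\Lambda^iE))=0$ for $j\neq i$, and $T$ acts trivially on $H^i(X,\LL(\Lambda^iE))$.
The dimension of this space is the number of $w\in W$ for which $\Gamma_w:=w\Delta^+\cap\Delta^+$ is a subset of $\Psi$ with
$i$ elements.
\end{proposition}
{\it Proof:} Put ${\cal F}:=\LL(\Lambda^iE)$. The point $wB$ has a $T$-stable open neighbourhood $O_w$ which is identified with
the product of the root groups $U_{-\beta}$, $\beta\in w\Delta^+$. It is an affine space with coordinates $z_{\beta}$ of
weight $\beta$. The Schubert cell $X_w=BwB/B$ is the subspace of $O_w$ defined by $z_{\beta}=0$ for $\beta\in\Gamma_w$.
On $O_w$ the bundle ${\cal F}$ is $T$-equivariantly trivial. It has a basis $\epsilon_J$ indexed by the
subsets $J\subset\Psi\cap w\Delta^+$ with $i$ elements, where $\epsilon_J$ has weight $\sum_{\beta\in J}\beta$.

Therefore $H^j_{X_w}(O_w,{\cal F})$ vanishes for $j\neq|\Gamma_w|$. For $j=|\Gamma_w|$ it has the basis
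\begin{equation}
\epsilon_J\prod_{\beta\in w\Delta^+}z_{\beta}^{n_{\beta}},\qquad
n_{\beta}\leq-1\mbox{ for }\beta>0,\quad n_{\beta}\geq0\mbox{ for }\beta<0 .
\end{equation}
The weight of this element is $\sum_{\beta}(n_{\beta}+1_J(\beta))\beta$, where $1_J$ is the indicator function of $J$.
Each summand is a non-positive multiple of a positive root. The sum is zero only if $J=\Gamma_w$ and $n_{\beta}=-1_J(\beta)$ for all
$\beta$. So the weight zero occurs if and only if $\Gamma_w\subset\Psi$ and $j=|\Gamma_w|=i$, and then it occurs once.

Number the cells by decreasing dimension and let $Y_l$ be the union of the first $l$ of them. Then $Y_l$ is open in $X$, and its last
cell $X_w$ is closed in $Y_l$. By excision we get long exact sequences of rational $T$-modules
\begin{equation}
\label{longexact}
\cdots\to H^j_{X_w}(O_w,{\cal F})\to H^j(Y_l,{\cal F})\to H^j(Y_{l-1},{\cal F})\to\cdots
\end{equation}
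By induction, every weight of $H^j(X,{\cal F})$ is a non-positive combination of positive roots.
As this space is a $G$-module, its set of weights is stable under the longest element of $W$. Hence zero is its only weight.
Now pass to the zero weight spaces in (\ref{longexact}). All local terms then lie in the single degree $j=i$,
and the proposition follows. \qed

\section{The Grothendieck-Springer Algebra}

In this section we study the algebra $M:=H^0(\widetilde{V},\OO)$, graded by the degree along the fibres of $\widetilde{V}\to X$.
Through $\pi$ and $q$ it is an algebra over each of the polynomial rings
\begin{equation}
S:=k[V],\qquad P:=k[V_0]=k[\xi_1,\dots,\xi_r].
\end{equation}
We write $\m_v\subset S$ and $\p_x\subset P$ for the maximal ideals of $v\in V$ and $x\in V_0$, and we set
\begin{equation}
M(v):=M/\m_vM,\qquad A:=M(0),\qquad C:=A/\p_0A .
\end{equation}
Each $M(v)$ is a $P$-algebra. The algebras $A$ and $C$ are graded with $k$ in degree zero.

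\subsection{Two Freeness Results}

\begin{proposition}
\label{freeS}
(i) $H^j(\widetilde{V},\OO)=0$ for $j>0$.\\
(ii) $M$ is a free $S$-module of finite rank, and $A^i\cong H^i(X,\LL(\Lambda^iE))$ as $G$-modules.
In particular $T$ acts trivially on $A$.
\end{proposition}
{\it Proof:} The exact sequence
\begin{equation}
\label{tautological}
0\to\LL(E)\to V^*\otimes\OO_X\to\LL(V_{\geq}^*)\to0
\end{equation}
gives a Koszul resolution $\KK_{\bullet}$ of the direct image of $\OO_{\widetilde{V}}$ on $X$. Its terms are
$\KK_i=S(-i)\otimes_k\LL(\Lambda^iE)$. The hypercohomology spectral sequence reads
\begin{equation}
E_1^{-i,j}=S(-i)\otimes_kH^j(X,\LL(\Lambda^iE))\;\Longrightarrow\;H^{j-i}(\widetilde{V},\OO).
\end{equation}
By Proposition \ref{vanishing} it is concentrated in total degree zero. This proves (i). It also shows that $M$ has a finite filtration by
graded $G$-stable $S$-submodules with the free quotients $S(-i)\otimes H^i(X,\LL(\Lambda^iE))$, whence (ii). \qed

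The natural map $\widetilde{V}\to\mbox{Spec}\,M$ is proper and dominant, hence surjective. We record two consequences.
First, $\pi$ is surjective. Secondly, the $S$-module
\begin{equation}
Q_x:=M/\p_xM
\end{equation}
has support $\pi(q^{-1}(x))=F_x$.

\begin{proposition}
\label{freeP}
(i) $M$ is a free $P$-module.\\
(ii) Let $\mathfrak{a}\subset P$ be an ideal generated by a regular sequence, and let $Z\subset\widetilde{V}$ be the subscheme defined by
$q^*\mathfrak{a}$. Then $H^0(Z,\OO)=M/\mathfrak{a}M$ and $H^j(Z,\OO)=0$ for $j>0$.
\end{proposition}
{\it Proof:} Being finite and free over $S$, the graded ring $M$ is Cohen-Macaulay of dimension $n$.
By Lemma \ref{elementary} we have $\dim Q_0=\dim\N\leq n-r$. So the homogeneous elements $\xi_1,\dots,\xi_r$ form a regular sequence in $M$,
which is equivalent to (i).

Since $q$ is flat, the Koszul complex of the generators of $\mathfrak{a}$ resolves $\OO_Z$ by free $\OO_{\widetilde{V}}$-modules.
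These are acyclic by Proposition \ref{freeS}. Thus the cohomology of $\OO_Z$ is computed by the corresponding Koszul complex over $M$.
By (i) that complex is a resolution of $M/\mathfrak{a}M$. \qed

\begin{corollary}
\label{normaldomain}
For every $x\in V_0$ we have $Q_x=H^0(\widetilde{F}_x,\OO)$ and $H^j(\widetilde{F}_x,\OO)=0$ for $j>0$.
The ring $Q_x$ is a normal domain of dimension $n-r$. It contains $k[F_x]$ and is finite over it.
\end{corollary}
{\it Proof:} Apply Proposition \ref{freeP} to $\p_x$. The global functions on a smooth irreducible variety form a normal domain,
and the kernel of $S\to H^0(\widetilde{F}_x,\OO)$ is the ideal of $F_x$. The dimension is $n-r$ because $Q_x$ is the quotient of the
affine domain $M$ by a regular sequence of length $r$. \qed

\subsection{The Torus Action}

The following observation drives the proof of the main result.

\begin{lemma}
\label{constancy}
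For all $x\in V_0$ and $v\in F_x$ the $P$-algebras $M(v)$ and $M(x)$ are isomorphic.
\end{lemma}
{\it Proof:} The group $G$ acts on $M$ by $P$-algebra automorphisms, compatibly with its action on $S$. Hence $M(gv)\cong M(v)$, and we
may assume $v\in x+V_+$.

Since $T$ acts trivially on $A$, a homogeneous basis of $A$ lifts to homogeneous $T$-invariant elements $m_1,\dots,m_s\in M$.
They form a basis of the graded free $S$-module $M$, and we may take $m_1=1$. Write
\begin{equation}
m_am_b=\sum_c\gamma_{ab}^c\,m_c,\qquad q^*\xi_j=\sum_c\eta_j^c\,m_c,\qquad \gamma_{ab}^c,\,\eta_j^c\in S .
\end{equation}
The left hand sides are $T$-invariant and the coefficients are unique. Therefore the coefficients are $T$-invariant.
By Lemma \ref{elementary} they take the same values at $v$ and at $x$. These values determine the $P$-algebras $M(v)$ and $M(x)$. \qed

\subsection{The Adjoint Module}

For $V=\g$ the algebras $A$ and $C$ are familiar objects. This subsection is not needed for the proof of normality.

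Put $\CH^*_k:=\CH^*\otimes k$. As $\tor^*$ is the character group of $T$ tensored with $k$, the rule $d\lambda\mapsto c_1(\LL(\lambda))$
defines the {\it characteristic homomorphism} $c:k[\tor]\to\CH^*_k(X)$. We use two known facts.
The cycle class map $\CH^*_k(X)\to\bigoplus_iH^i(X,\Omega_X^i)$ is an isomorphism of algebras in every characteristic, see \cite{totaro}.
By a theorem of Grothendieck \cite{grothendieck}, the quotient of $\CH^*_k(X)$ by the ideal generated by $c(\tor^*)$ is $\CH^*_k(G)$.
One calls $p$ a {\it torsion prime} of $G$ if $c$ is not surjective, that is, if $\CH^*_k(G)\neq k$, see \cite{demazure}.

\begin{proposition}
\label{chow}
For $V=\g$ there is an isomorphism of graded algebras $A\cong\CH^*_k(X)$ which takes the structure map $P\to A$ to $c$.
Hence $C\cong\CH^*_k(G)$.
\end{proposition}
{\it Proof:} The Koszul complex $\KK_{\bullet}$ is a sheaf of differential graded algebras. Its reduction modulo $\m_0$ is
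$\bigoplus_i\Omega^i_X[i]$ with zero differential. On hypercohomology in degree zero the reduction map induces an algebra
homomorphism $M\to\bigoplus_iH^i(X,\Omega^i_X)$. A comparison of the two spectral sequences shows that it gives the isomorphism of
Proposition \ref{freeS} (ii).

In degree one this homomorphism is, up to sign, the connecting map $H^0(X,\LL(\bo^*))\to H^1(X,\Omega_X^1)$ of (\ref{tautological}).
For $V=\g$ that sequence is the dual of the Atiyah sequence of the $B$-torsor $G\to X$. So the section $q^*(d\lambda)$ is sent to
the Atiyah class of $\LL(\lambda)$, which is its first Chern class. All sign conventions involved depend only on the degree
and are absorbed by rescaling the graded pieces. \qed

\section{The Quotient Map, its Fibres and the Cross-Section}

We keep the notation of the previous sections and denote by $\chi:V\to V\git G:=\mbox{Spec}\,S^G$ the quotient map.
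We begin with the main result. After its proof we turn to the equations of $\N$ and to sections of $\chi$.

\begin{theorem}
\label{maintheorem}
Let $G$ be a connected reductive group over an algebraically closed field of arbitrary characteristic,
and let $V$ be a $G$-module of root type.\\
(i) The fibres of $\chi$, with their reduced structure, are the varieties $F_x$, $x\in V_0$.\\
(ii) Each $F_x$ is normal and a local complete intersection of codimension $r$ in $V$.\\
(iii) The ideal of $\N$ is generated by $r$ homogeneous polynomials.\\
In particular, the nilpotent varieties of $\g$ and of $\g^*$ are normal complete intersections.
\end{theorem}

The proof applies Lemma \ref{constancy} twice. The first application shows that the normal ring $Q_x$ is flat over $k[F_x]$.
The second shows that $F_x$ needs the same number of local equations at all of its points.
We write $I_x\subset S$ for the ideal of $F_x$.

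\begin{lemma}
\label{flat}
$Q_x$ is a locally free $k[F_x]$-module of some rank $\delta_x\geq1$. For $x=0$ it is a graded free module of rank
$\delta:=\dim C$.
\end{lemma}
{\it Proof:} The fibre of $Q_x$ at $v\in F_x$ is $M(v)/\p_xM(v)$. By Lemma \ref{constancy} its dimension does not depend on $v$.
A coherent sheaf of constant fibre dimension on a reduced variety is locally free. The rank is positive because $Q_x$ contains $k[F_x]$.
For $x=0$ the module is graded and projective, hence free, and its fibre at the origin is $C$. \qed

\begin{lemma}
\label{generators}
For every $v\in F_x$ we have $\dim I_x/\m_vI_x=r$.
\end{lemma}
{\it Proof:} By Propositions \ref{freeS} and \ref{freeP}, the Koszul complex of the elements $\xi_j-\xi_j(x)$ over $M$ is a
resolution of $Q_x$ by free $S$-modules. Hence $\mbox{Tor}_1^S(Q_x,S/\m_v)$ is the first homology group of the Koszul complex of the same
elements over $M(v)$. By Lemma \ref{constancy} its dimension is independent of $v\in F_x$.

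On the other hand, near $v$ the module $Q_x$ is isomorphic to $(S/I_x)^{\delta_x}$ by Lemma \ref{flat}. Therefore
\begin{equation}
\dim\mbox{Tor}_1^S(Q_x,S/\m_v)=\delta_x\,\dim\mbox{Tor}_1^S(S/I_x,S/\m_v)=\delta_x\,\dim I_x/\m_vI_x .
\end{equation}
So $\dim I_x/\m_vI_x$ is constant on $F_x$. At a smooth point it equals the codimension of $F_x$, which is $r$ by Corollary
\ref{normaldomain}. \qed

{\it Proof of Theorem \ref{maintheorem}:}
(i) The $F_x$ cover $V$ because $\pi$ is surjective. A point $v$ lies in $F_x$ if and only if $M(v)/\p_xM(v)\neq0$.
If this holds for one point of $F_y$, then by Lemma \ref{constancy} it holds for all of them. Hence $F_x$ and $F_y$ are either equal or
disjoint. Every invariant is constant on each $F_x$ by Lemma \ref{elementary}. Conversely, the invariants of a reductive group separate
disjoint closed $G$-stable subsets, see \cite{git}, Appendix 1.C.

(ii) By Lemma \ref{flat} the ring $Q_x$ is faithfully flat over $R:=k[F_x]$. Let $a,b\in R$ with $b\neq 0$, and suppose that $a/b$ is integral over $R$.
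Since $Q_x$ is a normal domain we get $a\in bQ_x\cap R=bR$. Thus $R$ is normal.
By Lemma \ref{generators} and Nakayama's lemma, $I_x$ is locally generated by $r=\mbox{codim}\,F_x$ elements.

(iii) The ideal $I_0$ is homogeneous. Apply Lemma \ref{generators} with $x=v=0$ and the graded version of Nakayama's lemma. \qed

We now describe the equations of $\N$. Fix homogeneous generators $f_1,\dots,f_r$ of $I_0$, of degrees $e_1,\dots,e_r$.
Let $\bar{f}_i\in P$ be the restriction of $f_i$ to $V_0$, and let $\bar{I}\subset P$ be the ideal generated by the $\bar{f}_i$.
By Lemma \ref{elementary} the $\bar{f}_i$ have the origin as their only common zero. So they form a regular sequence, and
$\dim P/\bar{I}=e_1\cdots e_r$.

\begin{theorem}
\label{equations}
(i) The degrees $e_i$ are determined by the identity
\begin{equation}
\label{hilbert}
h_C(t)\prod_{i=1}^r(1-t^{e_i})=h_A(t)\,(1-t)^r .
\end{equation}
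In particular $\delta\,e_1\cdots e_r=\dim A$.\\
(ii) $\bar{I}$ is the kernel of $P\to A$, and $A$ is a free $P/\bar{I}$-module of rank $\delta$.
\end{theorem}
{\it Proof:} Divided by $(1-t)^n$, both sides of (\ref{hilbert}) are the Hilbert series of $Q_0$. For the left hand side this follows from
Lemma \ref{flat} and Theorem \ref{maintheorem}, and for the right hand side from Propositions \ref{freeS} and \ref{freeP}.
For (ii) we first prove:

{\sl Claim:} $I_0M=\bar{I}M$, where $I_0$ acts through $\pi$ and $\bar{I}$ through $q$.

Let $S':=k[V_{\geq}]=P\otimes k[V_+]$. Since $Q_0\cong(S/I_0)^{\delta}$, the annihilator of the restriction $Q_0|_{V_{\geq}}$ is $I_0S'$, and
the annihilator of $Q_0|_{V_0}$ is $\bar{I}$. Now $Q_0$ is the cokernel of the $S$-linear map $(\xi_1,\dots,\xi_r):M^r\to M$.
In the basis $m_1,\dots,m_s$ of Lemma \ref{constancy} the matrix of this map has $T$-invariant entries.
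By Lemma \ref{elementary} their restrictions to $V_{\geq}$ lie in $P$. Hence $Q_0|_{V_{\geq}}\cong Q_0|_{V_0}\otimes_kk[V_+]$, and comparing
annihilators gives $I_0S'=\bar{I}S'$.

Let $f\in I_0$. As $I_0$ is $G$-stable, the function $(g,v)\mapsto f(gv)$ on $G\times V_{\geq}$ lies in
$k[G]\otimes I_0S'=k[G]\otimes\bar{I}S'$. This means that $\pi^*f$ vanishes on the subscheme of $\widetilde{V}$ defined by $q^*\bar{I}$.
Proposition \ref{freeP} (ii) yields $I_0M\subset\bar{I}M$. Since $M$ is free over $S$ and over $P$, both ideals are generated by
regular sequences of degrees $e_1,\dots,e_r$. So they have the same Hilbert series and coincide. \hfill$\diamondsuit$

By the claim $\bar{I}M\subset\m_0M$, so $A$ is a module over $P/\bar{I}$. It is generated by $\dim C=\delta$ elements, and by (i)
its dimension is $\delta\,\dim P/\bar{I}$. Hence it is free, and in particular faithful. \qed

Let $d_1,\dots,d_r$ be the degrees of the basic invariants of $W$ acting on the rational co-character space of $T$.

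\begin{corollary}
\label{adjointcase}
Let $V=\g$.\\
(i) The ideal of the scheme $\N\cap\tor$ is the kernel of the characteristic homomorphism $c$.\\
(ii) The degrees of the equations of $\N$ are given by
\begin{equation}
\label{degrees}
\prod_{i=1}^r(1-t^{e_i})=\frac{\prod_{i=1}^r(1-t^{d_i})}{h_{\CH^*_k(G)}(t)} .
\end{equation}
(iii) The Springer map $\mu$ is generically finite and purely inseparable of degree $\delta=\dim\CH^*_k(G)$. It is birational if and only if
$p$ is not a torsion prime of $G$.
\end{corollary}
{\it Proof:} By Propositions \ref{vanishing} and \ref{freeS}, $h_A(t)$ is the Poincar\'e polynomial $\prod_i(1-t^{d_i})/(1-t)$ of $W$.
So (i) and (ii) follow from Theorem \ref{equations} and Proposition \ref{chow}.
The Stein factorisation of $\mu$ is $\widetilde{F}_0\to\mbox{Spec}\,Q_0\to\N$. All three varieties have dimension $|\Delta|$,
so the first map is birational. The second is finite and flat of degree $\delta$. By Lemma \ref{constancy} each of its fibres is the spectrum
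of the local ring $C$. Hence it is bijective, and thus purely inseparable. \qed

{\it Remarks:} i) That the kernel of $c$ is generated by a regular sequence, and that $\CH^*_k(X)$ is free over the image of $c$, are
results of Kac \cite{kac}. Theorem \ref{equations} recovers them and adds that this regular sequence extends to
equations of the nilpotent variety.

ii) For $G=PGL_2$ and $p=2$ we get $e_1=1$ and $\delta=2$. So $\N$ is a plane, in agreement with the example in \cite{cotner}, Section 1.1.

\medskip
Our last topic is the cross-section. Assume from now on that $\Psi=\Delta$. Choose a non-zero vector in $V_{\alpha}$ for each
simple root $\alpha$, and let $u\in V_+$ be the sum of these vectors.

\begin{lemma}
\label{smoothpoint}
$\N$ is smooth at $u$.
\end{lemma}
{\it Proof:} Suppose $u\in bwV_+$ with $b\in B$ and $w\in W$. The vector $b^{-1}u$ has a non-zero component in $V_{\alpha}$ for every
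simple root $\alpha$. Hence $w\Delta^+$ contains all simple roots, and $w=1$. So $\mu^{-1}(u)$ is a single point, and the proper map
$\mu$ is finite over a neighbourhood of $u$. Over this neighbourhood $\widetilde{F}_0$ coincides with $\mbox{Spec}\,Q_0$, so $\mu$ is
flat there by Lemma \ref{flat}. Regularity descends along faithfully flat maps. \qed

We let $\Gm$ act on $V$ by
\begin{equation}
t*v:=t^2\,\check{\nu}(t)^{-1}v .
\end{equation}
This action fixes $u$ and preserves $\N$. Its weights on $V_0$ and on the $V_{\alpha}$ with $\alpha<0$ are positive.
Since $T_u\N$ contains $V_+$, it has a $\Gm$-stable complement $\sli$ in $V$ on which all weights are positive.
By Lemma \ref{smoothpoint} we have $\dim\sli=r$.

Restriction to $V_0$ gives a $T$-equivariant surjection $I_0/\m_0I_0\to\bar{I}/\p_0\bar{I}$ between spaces of dimension $r$.
So $T$ acts trivially on $I_0/\m_0I_0$, and the generators $f_i$ can be chosen $T$-invariant.

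\begin{proposition}
\label{slice}
For any $T$-invariant homogeneous generators $f_1,\dots,f_r$ of $I_0$, the map $f=(f_1,\dots,f_r):u+\sli\to k^r$ is an isomorphism.
\end{proposition}
{\it Proof:} We use a standard argument, see \cite{slodowy}, Section 8.1. We have $f_i(t*v)=t^{2e_i}f_i(v)$, so $f^*$ is a
graded homomorphism between positively graded polynomial rings in $r$ variables. The common kernel of the differentials of the $f_i$ at $u$
is $T_u\N$. Hence the differential of $f$ at $u$ is bijective, that is, $f^*$ is bijective on indecomposable elements.
Thus $f^*$ is surjective. It is injective because both rings are domains of dimension $r$. \qed

\begin{theorem}
\label{sections}
For $\Psi=\Delta$ the following statements are equivalent:\\
(a) The quotient map $\chi$ has a section.\\
(b) The scheme $\chi^{-1}(\chi(0))$ is reduced, that is, $I_0$ is generated by $G$-invariants.\\
(c) $\chi$ restricts to an isomorphism $u+\sli\to V\git G$.
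\end{theorem}
{\it Proof:} By Theorem \ref{maintheorem} the variety $V\git G$ has dimension $r$. Clearly (c) implies (a).

Assume (a). Let $v\in\N$ be the value of a section at $o:=\chi(0)$. The differential of $\chi$ at $v$ maps $V$ onto $T_o(V\git G)$.
Its kernel is the tangent space of the scheme $\chi^{-1}(o)$ at $v$, which has dimension at least $n-r$. Its image has dimension at least $r$.
So both bounds are attained. It follows that $S^G$ is generated by $r$ homogeneous elements and that $\chi^{-1}(o)$ is smooth at $v$.
Thus $\chi^{-1}(o)$ is an irreducible and generically reduced complete intersection. Such a scheme is reduced.

Assume (b). Then we can choose the $f_i$ in $S^G$. By Proposition \ref{slice} the restriction of $\chi$ to $u+\sli$ has a left inverse,
so it is a closed immersion. Since $V\git G$ is reduced and irreducible of dimension $r$, we obtain (c). \qed

\begin{corollary}
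\label{oddprimes}
Let $p>2$. The adjoint quotient map $\g\to\g\git G$ has a section if and only if $p$ is not a torsion prime of $G$.
At an odd torsion prime the ideal of the nilpotent variety is never generated by invariants.
\end{corollary}
{\it Proof:} Assume that (b) holds and choose the $f_i$ in $S^G$. Then the $\bar{f}_i$ are $W$-invariant.
For odd $p$ the kernel of $GL_r(\Z)\to GL_r(\Z/p\Z)$ is torsion free, so $W$ acts faithfully on $\tor$. Hence
\begin{equation}
|W|\leq[k(\tor):k(\bar{f}_1,\dots,\bar{f}_r)]=e_1\cdots e_r=|W|/\delta .
\end{equation}
Therefore $\delta=1$, and $p$ is not a torsion prime.

The converse is essentially known, compare \cite{bouthiercesnavicius}. If $p$ is not a torsion prime, then by \cite{demazure} the ideal
$\ker c=\bar{I}$ is generated by homogeneous $W$-invariants. For $p\neq2$ restriction is an isomorphism $k[\g]^G\to k[\tor]^W$, see
\cite{jantzen}, Section 7. So these generators extend to $G$-invariant elements of $I_0$. The extensions generate $I_0$ because
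$I_0/\m_0I_0\cong\bar{I}/\p_0\bar{I}$. \qed

{\it Remark:} The hypothesis $p>2$ cannot be dropped. For $\mbox{G}_2$ and the torsion prime $2$ the Weyl group acts on $\tor$ through
$GL_2(\Z/2\Z)$, whose basic invariants have degrees $2$ and $3$. They extend to invariants on $\g$ by the
restriction theorem of \cite{chaputromagny}, and so they lie in $\bar{I}$. They generate an ideal of colength $6=e_1e_2$, which must be $\bar{I}$.
As in the proof above, (b) follows.

\appendix
\section*{Appendix}

The algebras $\CH^*_k(G)$ were determined by Kac \cite{kac}. They are tensor products of truncated polynomial algebras $k[y]/(y^b)$,
and we record such a factor by the pair $(a,b)$ with $a=\deg y$. By (\ref{degrees}), the list of the $e_i$ arises from the list of the
$d_i$ by replacing $ab$ with $a$ for each factor. The table gives the outcome for the exceptional groups at their torsion primes.
The isogeny type is indicated only where it matters. At all other primes $\delta=1$ and $e_i=d_i$.

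\begin{center}
\begin{tabular}{|c|c|l|c|l|}
type & $p$ & factors $(a,b)$ & $\delta$ & $e_1,\dots,e_r$\\
\hline
$\mbox{G}_2$ & $2$ & $(3,2)$ & $2$ & $2,3$\\
\hline
$\mbox{F}_4$ & $2$ & $(3,2)$ & $2$ & $2,3,8,12$\\
$\mbox{F}_4$ & $3$ & $(4,3)$ & $3$ & $2,4,6,8$\\
\hline
$\mbox{E}_6$ & $2$ & $(3,2)$ & $2$ & $2,3,5,8,9,12$\\
$\mbox{E}_6^{\rm sc}$ & $3$ & $(4,3)$ & $3$ & $2,4,5,6,8,9$\\
$\mbox{E}_6^{\rm ad}$ & $3$ & $(1,9),(4,3)$ & $27$ & $1,2,4,5,6,8$\\
\hline
$\mbox{E}_7^{\rm sc}$ & $2$ & $(3,2),(5,2),(9,2)$ & $8$ & $2,3,5,8,9,12,14$\\
$\mbox{E}_7^{\rm ad}$ & $2$ & $(1,2),(3,2),(5,2),(9,2)$ & $16$ & $1,3,5,8,9,12,14$\\
$\mbox{E}_7$ & $3$ & $(4,3)$ & $3$ & $2,4,6,8,10,14,18$\\
\hline
$\mbox{E}_8$ & $2$ & $(3,8),(5,4),(9,2),(15,2)$ & $128$ & $2,3,5,8,9,12,14,15$\\
$\mbox{E}_8$ & $3$ & $(4,3),(10,3)$ & $9$ & $2,4,8,10,14,18,20,24$\\
$\mbox{E}_8$ & $5$ & $(6,5)$ & $5$ & $2,6,8,12,14,18,20,24$\\
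\hline
\end{tabular}
\end{center}
\begin{center}
{\large T}ABLE 1: The degree $\delta$ of the Springer map and the degrees of the equations of $\N\subset\g$
\end{center}

\begin{thebibliography}{99}

\bibitem{bouthiercesnavicius} A. Bouthier, K. \v{C}esnavi\v{c}ius, {\it Torsors on loop groups and the Hitchin fibration},
Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022), 791--864.

\bibitem{carrelllieberman} J. B. Carrell, D. I. Lieberman, {\it Vector fields and Chern numbers}, Math. Ann. 225 (1977), 263--273.

\bibitem{chaputromagny} P.-E. Chaput, M. Romagny, {\it On the adjoint quotient of Chevalley groups over arbitrary base schemes},
J. Inst. Math. Jussieu 9 (2010), 673--704.

\bibitem{cotner} S. Cotner, {\it Central isogenies and conjugacy classes in reductive groups}, arXiv:2607.00088.

\bibitem{demazure} M. Demazure, {\it Invariants sym\'etriques entiers des groupes de Weyl et torsion}, Invent. Math. 21 (1973), 287--301.

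\bibitem{grothendieck} A. Grothendieck, {\it Torsion homologique et sections rationnelles}, S\'eminaire C. Chevalley,
Anneaux de Chow et applications (1958), expos\'e 5.

\bibitem{hauselrychlewicz} T. Hausel, K. Rychlewicz, {\it Spectrum of equivariant cohomology as a fixed point scheme}, arXiv:2212.11836.

\bibitem{hesselink} W. H. Hesselink, {\it Cohomology and the resolution of the nilpotent variety}, Math. Ann. 223 (1976), 249--252.

\bibitem{jantzen} J. C. Jantzen, {\it Nilpotent orbits in representation theory}, in: Lie Theory, Progr. Math. 228, Birkh\"auser, 2004, 1--211.

\bibitem{kac} V. G. Kac, {\it Torsion in cohomology of compact Lie groups and Chow rings of reductive algebraic groups},
Invent. Math. 80 (1985), 69--79.

\bibitem{kempf:collapsing} G. R. Kempf, {\it On the collapsing of homogeneous bundles}, Invent. Math. 37 (1976), 229--239.

\bibitem{kempf:cousin} G. R. Kempf, {\it The Grothendieck-Cousin complex of an induced representation}, Adv. Math. 29 (1978), 310--396.

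\bibitem{kostant} B. Kostant, {\it Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963), 327--404.

\bibitem{klt} S. Kumar, N. Lauritzen, J. F. Thomsen, {\it Frobenius splitting of cotangent bundles of flag varieties},
Invent. Math. 136 (1999), 603--621.

\bibitem{mathers} R. Mathers, {\it Normality of the dual nilcone in positive characteristic}, preprint.

\bibitem{milicic} D. Mili\v{c}i\'c, {\it Localization and representation theory of reductive Lie groups}, book manuscript.

\bibitem{git} D. Mumford, J. Fogarty, F. Kirwan, {\it Geometric invariant theory}, third edition, Springer, 1994.

\bibitem{slodowy} P. Slodowy, {\it Simple singularities and simple algebraic groups}, Lecture Notes in Math. 815, Springer, 1980.

\bibitem{totaro} B. Totaro, {\it Hodge theory of classifying stacks}, Duke Math. J. 167 (2018), 1573--1621.

\bibitem{veldkamp} F. D. Veldkamp, {\it The center of the universal enveloping algebra of a Lie algebra in characteristic $p$},
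Ann. Sci. \'Ec. Norm. Sup\'er. 5 (1972), 217--240.

\end{thebibliography}
\end{document}
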